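\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{subtheorem}[subsubsection]{Theorem}
\newtheorem{subcorollary}[subsubsection]{Corollary}
\newtheorem{subproposition}[subsubsection]{Proposition}
\newtheorem{sublemma}[subsubsection]{Lemma}
\newtheorem{subdefinition}[subsubsection]{Definition}
\theoremstyle{definition}
\newtheorem{conventions}[subsection]{Notations and Conventions}
\newtheorem{subremark}[subsubsection]{Remark}
\newtheorem{subexample}[subsubsection]{Example}
\newtheorem{anitem}[subsubsection]{}
\newtheorem{blank}[subsection]{}

\newcommand{\bb}{\mathbb}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\git}{/\!\!/}
\newcommand{\pH}{{}^p\!\mathscr H}
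\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{Attractors, Nearby Cycles, and the Intersection Cohomology of GIT Quotients in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the intersection complex of the quotient of a smooth scheme by a reductive group commutes with reduction modulo $p,$ for every prime $p$ and with no condition on the stabilizers. The same holds for a singular scheme, provided that its own intersection complex commutes with reduction and that its stable points are dense. It follows that the intersection Betti numbers of GIT quotients of smooth projective schemes over $\bb Z$ do not depend on the characteristic.
\end{abstract}

\section{Introduction}

Many moduli spaces are constructed as quotients in geometric invariant theory. When there are strictly semistable points these quotients are usually singular, and one studies their topology through intersection cohomology. Over $\bb C,$ Kirwan \cite{Kir} gave an algorithm for their intersection Betti numbers, based on her partial desingularization and on Luna's slice theorem.

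Seshadri \cite{Ses} extended geometric invariant theory to schemes over $\bb Z.$ The moduli space of semistable hypersurfaces of given degree and dimension, for instance, is the complex fiber of a projective $\bb Z$-scheme, and the question arises whether the numbers computed over $\bb C$ remain valid modulo $p.$ By generic base change (\cite{SGA}, Th.\ finitude) they do outside an unspecified finite set of primes. The closest earlier result known to us is due to de Cataldo, Fernandez Herrero and Ib\'a\~nez N\'u\~nez \cite{dCFI}. They prove a relative slice theorem at points with linearly reductive stabilizer, and deduce that a proper good moduli space of a smooth family of stacks has equisingular fibers, with isomorphic intersection cohomology. In characteristic $p$ their hypothesis fails as soon as the stabilizer of a closed orbit contains an element of order $p,$ and the orbit types can then change under reduction (\ref{ex-sl2}). In this article we show that there are nevertheless no exceptional primes.

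\begin{blank}\label{def-quot}
Let $G$ be a split reductive group scheme with connected fibers, acting on a scheme $X$ over some base. By a \textit{quotient} of $X$ we mean an affine $G$-invariant morphism $\pi:X\to M$ such that $\cO_M=(\pi_*\cO_X)^G,$ and we write $M=X\git G.$ The basic example is the semistable locus of a projective scheme with a linearized ample line bundle; in this case $M$ is projective. For a representation $V$ we abbreviate $\bb P(V)^{\mathrm{ss}}\git G$ to $\bb P(V)\git G.$
\end{blank}

For smooth schemes with proper quotient, our result has the following global form.

\begin{theorem}\label{intro-thm}
Let $S_0$ be a connected scheme of finite type over $\bb Z[1/\ell],$ and let $X$ be a smooth $S_0$-scheme with an action of $G,$ having a quotient that is proper over $S_0.$ Then for each $n$ the dimension of $IH^n(X_b\git G,\overline{\bb Q}_\ell)$ is the same for all geometric points $b$ of $S_0.$ In particular, if $V$ is a representation of $G$ on a free $\bb Z$-module of finite rank, then
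$$
\dim IH^n(\bb P(V_{\overline{\bb F}_p})\git G,\overline{\bb Q}_\ell)=\dim IH^n(\bb P(V_{\bb C})\git G,\bb Q)
$$
for every prime $p$ and every $\ell\ne p.$
\end{theorem}

The underlying statement about sheaves, which allows $X$ to be singular, is (\ref{main}), and (\ref{coeff}) is a version with coefficients. We also deduce that the intersection Betti numbers of $V\git G$ and $\bb P(V)\git G,$ for a modular representation $V,$ depend only on the character of $V$ (\ref{character}).

Let us indicate where the difficulty lies. The direct image from the stack $[X/G]$ to $M$ behaves like a proper direct image. This implies only that the limit of the intersection complex of the generic fiber is a semisimple perverse sheaf containing the intersection complex of the special fiber. There could be further summands, as there are when a smooth surface acquires a node. To exclude them, we exhibit the intersection complex of the special fiber as the kernel of a restriction map to the attractors of one-parameter subgroups. This map is defined over the whole base, and neither its source nor its target has vanishing cycles. Its kernel is computed from weights and the Hilbert--Mumford theorem, so no slice theorem is needed.

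\textbf{Organization.} In \S\ref{sec-direct} we show that the direct image from $[X/G]$ to $M$ preserves local acyclicity and purity. In \S\ref{sec-attr} we study the restriction to attractors and compute its kernel over a finite field. In \S\ref{sec-main} we prove the specialization theorem, deduce the global statements, and give some examples.

\begin{conventions}\

\begin{anitem}
Let $R$ be a complete DVR with uniformizer $\varpi$ and finite residue field of characteristic $p\ne\ell.$ It may be of mixed or of equal characteristic. Put $S=\Spec R,$ with generic point $\eta,$ closed point $s,$ and geometric points $\bar\eta,\bar s$ above them. Schemes are separated and of finite type over the base, which is $S$ unless another one is named. We fix a split maximal torus and a Borel subgroup $T\subset B\subset G.$
\end{anitem}

\begin{anitem}
Sheaves have coefficients in $\Lambda=\overline{\bb Q}_\ell,$ and all functors are derived. For the six operations and the middle perverse $t$-structure on stacks we refer to \cite{LO1,LO2,LZ}. Perverse sheaves will occur only on fibers over $S,$ and $\pH^i$ denotes perverse cohomology.
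\end{anitem}

\begin{anitem}
The intersection complex $IC_Y$ of a scheme or stack $Y$ of pure dimension $d$ over a field is normalized to be perverse, and $IH^n(Y)=H^{n-d}(Y,IC_Y).$ For a disjoint union we take the sum over the components. Weights are as in (\cite{BBD}, 5.1). The weights of a complex on a quotient stack $[Y/H]$ are those of its pullback to $Y.$
\end{anitem}
\end{conventions}

\section{Direct image to the quotient}\label{sec-direct}

We fix a quotient $\pi:X\to M,$ put $\cX=[X/G],$ and let $q:\cX\to M$ be the induced map. In general $q$ is not separated. We will approximate it by proper maps.

\begin{blank}\label{git}
We use the following facts from invariant theory.

(a) The invariants of a $G$-algebra of finite type form an algebra of finite type. The map $q$ is surjective and universally closed, and each geometric fiber of $\pi$ contains exactly one closed orbit. The formation of $M$ commutes with flat base change, and with arbitrary base change up to a universal homeomorphism. See \cite{Ses} and (\cite{Alp}, Main Theorem and \S9).

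(b) Let $x$ be a point of a geometric fiber of $\pi.$ If its orbit is closed, the reduced identity component of its stabilizer is reductive \cite{Ric}. In any case there is a cocharacter $\lambda$ such that $\lim_{t\to0}\lambda(t)x$ exists and lies in the closed orbit (\cite{Kem}, 1.4).

(c) Let $F$ be a projective space with a linear action of $G,$ or the flag scheme $G/B,$ and let $\mathscr L$ be a linearized ample line bundle on $F.$ Consider the graded $\cO_M$-algebra
$$
\bigoplus_{n\ge0}\big(\pi_*\cO_X\otimes_R\Gamma(F,\mathscr L^n)\big)^G.
$$
The \textit{semistable locus} in $X\times F$ is the open set where some homogeneous local section of positive degree does not vanish. It has a quotient, namely the $\Proj$ of this algebra, which is proper over $M$ by (a).

The points of $X$ with stabilizer of positive dimension form a closed invariant subset, so its image $Z\subset M$ is closed. Let $i:Z\to M$ be the inclusion and $j:U\to M$ the complementary open immersion. The \textit{stable locus} is $X^{\mathrm{st}}=\pi^{-1}(U).$
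\end{blank}

\begin{blank}\label{acyclic}
For a scheme $Y$ and $K\in D_c^-(Y),$ let $\Psi(K_\eta)\in D^-_c(Y_{\bar s})$ be the complex of nearby cycles, and let $\Phi(K)$ be the cone of the specialization map $K_{\bar s}\to\Psi(K_\eta).$ We call $K$ \textit{locally acyclic} if $\Phi(K)=0.$ A complex on a quotient stack $[Y/H]$ is locally acyclic if its pullback to $Y$ is. This property is preserved by cones, direct summands, smooth pullbacks and representable proper direct images. The functor $\Psi$ has finite cohomological dimension, and it is exact for the perverse $t$-structures (\cite{Ill}, 4.5).
\end{blank}

\begin{lemma}\label{finite}
Suppose that $X=X^{\mathrm{st}}.$

\emph{(i)} The functors $q_!$ and $q_*$ are isomorphic on $D^b_c,$ and they are exact for the standard $t$-structures. This holds over $S$ and over its fibers.

\emph{(ii)} The functor $q_!$ preserves local acyclicity on $D^b_c.$

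\emph{(iii)} Over $\eta$ and over $s,$ the functor $q_!$ is perverse $t$-exact and takes the intersection complex to the intersection complex. Over $s$ it preserves the conditions ``of weights $\le w$'' and ``pure of weight $w$''.
\end{lemma}

\begin{proof}
(i) The diagonal of $\cX$ is affine and quasi-finite, so $q$ is a separated coarse moduli map by (\cite{Alp}, 8.3.2). It is therefore a proper universal homeomorphism with finite diagonal, and the natural map $q_!\to q_*$ is an isomorphism (\cite{Ols2}, 5.17). (There is a finite surjection $\nu$ from a scheme to $\cX$ by (\cite{EHKV}, 2.7), and the map is an isomorphism on complexes of the form $\nu_*K.$ These generate $D^b_c(\cX)$ under cones and summands, as one sees from the trace of $\nu$ over strata where $\nu$ is flat.) The functor $q_*$ is left exact, and $q_!$ is right exact because the fibers of $q$ have dimension 0.

(ii) By proper base change (\cite{Ols1}, 1.3), $q_*$ commutes with $\Phi.$

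(iii) By (i), $q_!$ commutes with Verdier duality and with the functors $\mathscr H^n,$ and it does not increase the dimension of supports. Hence it preserves the support and cosupport conditions that define perverse sheaves, and also the strict conditions that characterize intersection complexes. Since $q_*\Lambda=\Lambda,$ the first assertion follows. The stalks of $q_!K$ are the coinvariants of finite groups acting on the stalks of $K,$ so $q_!$ preserves upper bounds on weights. By duality it preserves lower bounds.
\end{proof}

\begin{lemma}\label{approx}
\emph{(i)} There is an invariant open subscheme $X'\subset X\times G/B$ which contains $X^{\mathrm{st}}\times G/B,$ has finite stabilizers, and has a quotient that is proper over $M.$

\emph{(ii)} Let $N\ge1.$ There are a smooth projective $G$-scheme $F,$ with geometrically connected fibers and a linearized ample line bundle, and an invariant open subscheme $X'\subset X\times F$ with the following properties: $X'$ has finite stabilizers, it has a quotient that is proper over $M,$ and its complement has codimension $\ge N$ in every fiber of $X\times F\to X.$
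\end{lemma}

\begin{proof}
(i) Cover $M$ by finitely many affine open sets, and choose finitely many $T$-eigenfunctions generating the coordinate rings of their preimages. The stabilizer in $T$ of a geometric point $x$ is the intersection of the kernels of the weights of those generators that do not vanish at $x.$ Its reduced identity component is thus either trivial or one of finitely many nontrivial subtori $T_1,\dots,T_r\subset T.$ Choose a character $\mu$ of $T$ that is nontrivial on each $T_a,$ and such that the associated line bundle $\mathscr L$ on $G/B$ is ample. Let $X'$ be the semistable locus (\ref{git} c).

Let $(x,b)$ be a geometric point of $X'$ whose orbit is closed in its fiber over $X'\git G,$ and let $H$ be the reduced identity component of its stabilizer. Then $H$ is reductive and lies in a Borel subgroup, so it is a torus. After conjugation, $b$ is the base point and $H\subset T.$ As $T$ fixes $b,$ the group $H$ is the reduced identity component of the stabilizer of $x$ in $T.$ An invariant section of a positive power of $\mathscr L$ is nonzero at $(x,b),$ so $\mu$ is trivial on $H.$ Hence $H=1.$ Every orbit has a closed orbit in its closure, so all stabilizers on $X'$ are finite.

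It remains to see that $(x,b)\in X'$ when $x$ is stable. Let $C=\Spec\bigoplus_n\Gamma(G/B,\mathscr L^n)$ be the cone over $G/B,$ with vertex $0,$ and let $c\ne0$ be a point above $b.$ All stabilizers on $X^{\mathrm{st}}\times C$ are finite, so all orbits in its geometric fibers over $U$ are closed. The orbits of $(x,c)$ and $(x,0)$ are distinct, so an invariant function separates them (\ref{git} a). Functions of degree 0 agree at the two points. Therefore some homogeneous invariant of positive degree is nonzero at $(x,c).$

(ii) Embed $G$ in $SL_n,$ and let $\bb P$ be the projective space of $n\times(n+N-1)$ matrices, on which $G$ acts by left multiplication. The open set $\bb P^\circ$ of matrices of rank $n$ has finite stabilizers, and its complement has codimension $\ge N$ in each fiber. Let $X_1\subset X\times\bb P$ be the semistable locus for $\cO(1).$ The maximal minors are invariant sections of $\cO(n),$ so $X\times\bb P^\circ$ is the preimage of an open subset of $X_1\git G.$ Hence $X\times\bb P^\circ\subset X_1^{\mathrm{st}}.$ Now apply (i) to $X_1,$ and take $F=\bb P\times G/B.$
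\end{proof}

We can now remove the assumption on the stabilizers in (\ref{finite}). In general the complex $q_!K$ is only bounded above.

\begin{proposition}\label{push}
\emph{(i)} If $K\in D^b_c(\cX)$ is locally acyclic, then so is $q_!K.$

\emph{(ii)} If $K\in D^b_c(\cX_s)$ has weights $\le w$ \emph{(}resp.\ is pure of weight $w),$ then for every $n$ the perverse sheaf $\pH^n(q_!K)$ has weights $\le w+n$ \emph{(}resp.\ is pure of weight $w+n).$
\end{proposition}

\begin{proof}
Given $N,$ take $F$ and $X'$ as in (\ref{approx} ii), and let $e$ be the relative dimension of $F.$ Consider the maps
$$
r:[X\times F/G]\to\cX,\qquad q':[X'/G]\to X'\git G,\qquad f:X'\git G\to M.
$$
Put $\widetilde K=r_!r^*K(e)[2e].$ The $e$-th power of the Chern class of the ample bundle gives a map $K\to\widetilde K,$ and its composite with the trace $\widetilde K\to K$ is multiplication by the degree of $F.$ So $K$ is a direct summand of $\widetilde K.$

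Let $r'$ be the restriction of $r$ to the closed complement of $[X'/G].$ There is an exact triangle
$$
K_N\longrightarrow q_!\widetilde K\longrightarrow E_N\longrightarrow,
$$
where
$$
K_N=f_*q'_!\big(r^*K|_{[X'/G]}\big)(e)[2e],\qquad E_N=q_!r'_!r'^*K(e)[2e].
$$
The map $r'$ is representable, with fibers of dimension $\le e-N.$ Hence $E_N$ lies in $D^{\le c-2N},$ where $c$ depends only on $K$ and $q.$

(i) The complex $K_N$ is locally acyclic by (\ref{finite} ii). Thus $\Phi(q_!K)$ is a direct summand of $\Phi(E_N)$ for every $N.$ Since $\Phi$ has finite cohomological dimension on $M,$ we get $\Phi(q_!K)=0.$

(ii) Use the same triangle on the special fiber. For fixed $n$ and large $N$ we have $\pH^{n-1}(E_N)=\pH^n(E_N)=0,$ so $\pH^n(q_!K)$ is a direct summand of $\pH^n(K_N).$ As $r$ is smooth and $f$ is proper, $K_N$ has weights $\le w$ (resp.\ is pure of weight $w$) by (\ref{finite} iii) and (\cite{BBD}, 5.1.14). The claim follows from (\cite{BBD}, 5.4.1, 5.4.4).
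\end{proof}

\begin{subcorollary}\label{gm}
If $G=\Gm$ and $K\in D^b_c(\cX)$ is locally acyclic, then so is $\pi_!(K|_X).$
\end{subcorollary}

\begin{proof}
The projection $h:X\to\cX$ is a $\Gm$-torsor, so there is an exact triangle $K[-1]\to h_!h^*K\to K(-1)[-2]\to.$ Apply $q_!$ and use (\ref{push} i).
\end{proof}

\begin{subremark}
Over $\bb C,$ the analogue of (\ref{push}) is a theorem of Kinjo \cite{Kin}, who approximates $q$ by proper maps following the treatment of quivers in \cite{DM}. His induction on stabilizers uses the slice theorem. In (\ref{approx}) we have used instead a product with the flag variety, which is the algebraic form of the shift desingularization of \cite{MS}. See \cite{Woo} for an earlier application of the decomposition theorem to these quotients.
\end{subremark}

\section{Attractors}\label{sec-attr}

We keep the notation of \S\ref{sec-direct}. There is no reason for the restriction of $q_!K$ to $Z$ to be locally acyclic. In this section we replace $q^{-1}(Z)$ by a proper cover for which local acyclicity does hold (\ref{attr-acyclic}). We then show that restriction to this cover still cuts out the intermediate extension (\ref{kernel}).

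\subsection{A cover of the non-stable locus}

\begin{anitem}\label{attr-def}
Let $\lambda:\Gm\to T$ be a primitive cocharacter; in particular $\lambda\ne0.$ It defines a grading of $\cA=\pi_*\cO_X,$ in which $\cA_n$ consists of the functions $a$ such that $a(\lambda(t)x)=t^na(x).$ The \textit{attractor} $X^+_\lambda\subset X$ is the closed subscheme defined by the $\cA_n$ with $n<0,$ and the fixed scheme $X^0_\lambda$ is defined by the $\cA_n$ with $n\ne0.$ Taking the limit as $t\to0$ gives a retraction $\kappa:X^+_\lambda\to X^0_\lambda.$

Let $P_\lambda\supset L_\lambda$ be the parabolic and Levi subgroups of $G$ attached to $\lambda.$ They preserve $X^+_\lambda$ and $X^0_\lambda$ respectively, and $\kappa$ is equivariant for the projection $P_\lambda\to L_\lambda.$ The map
$$
g_\lambda:[X^+_\lambda/P_\lambda]\longrightarrow\cX
$$
is representable and proper, since $G/P_\lambda$ is projective. As $X^0_\lambda$ is affine over $M,$ it has a quotient $M_\lambda=X^0_\lambda\git L_\lambda,$ with an affine morphism $\nu_\lambda:M_\lambda\to M.$
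\end{anitem}

\begin{sublemma}\label{cover}
\emph{(i)} The morphism $\nu_\lambda$ is finite.

\emph{(ii)} There is a finite set $\mathscr C$ of primitive cocharacters such that the images of the $g_\lambda$ for $\lambda\in\mathscr C$ have union $q^{-1}(Z),$ and the images of the $\nu_\lambda$ have union $Z.$
\end{sublemma}

\begin{proof}
(i) The map $qg_\lambda$ is universally closed. It is the composite of $\nu_\lambda$ with the surjection $[X^+_\lambda/P_\lambda]\to M_\lambda$ induced by $\kappa.$ So $\nu_\lambda$ is universally closed, affine and of finite type, hence finite.

(ii) A point $x$ of $X^+_\lambda$ has the same image in $M$ as $\kappa(x),$ which is fixed by $\lambda.$ So $g_\lambda$ lands in $q^{-1}(Z).$

Conversely, let $x$ be a geometric point above $Z.$ By semicontinuity, the closed orbit in its fiber has stabilizers of positive dimension. If $x$ lies in that orbit, then by (\ref{git} b) it is fixed by a nonzero cocharacter. Otherwise, again by (\ref{git} b), it has a limit under a nonzero cocharacter. Conjugating this cocharacter into $T,$ we find that the orbit of $x$ meets some $X^+_\lambda.$

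Finally, $X^+_\lambda$ depends only on the signs of the pairings of $\lambda$ with the weights of the generators chosen in the proof of (\ref{approx} i). So finitely many $\lambda$ suffice. The maps $\nu_\lambda$ and $qg_\lambda$ have the same image, which gives the last assertion.
\end{proof}

We fix such a set, and write
$$
g:\coprod_{\lambda\in\mathscr C}[X^+_\lambda/P_\lambda]\longrightarrow\cX
$$
for the resulting proper map.

\subsection{Local acyclicity}

\begin{subproposition}\label{attr-acyclic}
If $K\in D^b_c(\cX)$ is locally acyclic, then so is $q_!g_*g^*K.$
\end{subproposition}

\begin{proof}
It suffices to treat one $\lambda,$ which we drop from the notation for $X^+,X^0,P$ and $L.$ Let $H\in D^b_c([X^0/L])$ be the direct image with proper supports of $K|_{[X^+/L]}$ along $\kappa.$

We first show that $H$ is locally acyclic. This is a form of Richarz's theorem that hyperbolic localization commutes with nearby cycles \cite{Rcz}, and in our situation it can be read off from (\ref{gm}). We may forget the $L$-equivariance. Let $\Gm$ act on $X$ through $\lambda,$ with quotient
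$$
\rho:X\to Q=\Spec_M\cA_0.
$$
Then $X^0$ is a closed subscheme of $Q,$ and the restriction of $\rho$ to $X^+$ is $\kappa.$ The open complement $W=X-X^+$ is covered by the non-vanishing loci of homogeneous functions of negative degree. It therefore has the $\Gm$-quotient $\Proj_Q\bigoplus_{n\ge0}\cA_{-n},$ which is proper over $Q.$ On $Q$ there is an exact triangle
$$
(\rho|_W)_!(K|_W)\longrightarrow\rho_!(K|_X)\longrightarrow H|_{X^0}\longrightarrow.
$$
The first two terms are locally acyclic by (\ref{gm}), applied to $W$ and to $X.$ Hence so is $H.$

The map $[X^+/L]\to[X^+/P]$ is a fibration whose fiber $P/L$ is an affine space, say of dimension $m.$ Let $q_\lambda:[X^0/L]\to M_\lambda$ be the quotient map. Computing the direct image with proper supports of $K|_{[X^+/L]}$ on $M$ in two ways, we find
$$
q_!g_{\lambda*}g_\lambda^*K(-m)[-2m]\simeq\nu_{\lambda!}q_{\lambda!}H.
$$
The right side is locally acyclic, by (\ref{push} i) for the group $L$ and by (\ref{cover} i).
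\end{proof}

\subsection{The intermediate extension as a kernel}

In this subsection all schemes, stacks and maps are restricted to the special fiber, and we omit the subscript $s.$

\begin{subproposition}\label{kernel}
Let $A$ be a pure perverse sheaf on $\cX,$ and put $A_U=j^*q_!A.$ Then $A_U$ is perverse, and the kernel of the restriction map
$$
\pH^0(q_!A)\longrightarrow\pH^0(q_!g_*g^*A)
$$
is $j_{!*}A_U.$ This kernel is semisimple over $\bar s.$
\end{subproposition}

\begin{proof}
The first assertion is (\ref{finite} iii). Let $w$ be the weight of $A,$ and let $\mathscr N$ be the kernel. By (\ref{push} ii), $\pH^0(q_!A)$ is pure of weight $w.$ So $\mathscr N$ is pure of weight $w,$ and it is semisimple over $\bar s$ (\cite{BBD}, 5.3.1, 5.3.8).

Let $\iota:q^{-1}(Z)\to\cX$ be the inclusion. The map $\Lambda\to g_*\Lambda$ factors through $\iota_*\Lambda;$ let $C$ be the cone of $\iota_*\Lambda\to g_*\Lambda.$ Since $g$ maps \textit{onto} $q^{-1}(Z),$ the sheaf $\mathscr H^{-1}(C)$ vanishes. For $n\ge0$ the sheaf $\mathscr H^n(C)$ is a quotient of $R^ng_*\Lambda,$ which has weights $\le n$ by (\cite{Del2}, 3.3.1). Thus $C$ has weights $\le0,$ and $A\otimes C$ has weights $\le w.$

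By base change and the projection formula we have exact triangles
$$
j_!A_U\to q_!A\to i_*i^*q_!A\to,\qquad i_*i^*q_!A\to q_!g_*g^*A\to q_!(A\otimes C)\to,
$$
and the restriction map is the composite through $i_*i^*q_!A.$ By the second triangle, the image of $\mathscr N$ in $\pH^0(i_*i^*q_!A)$ is a subquotient of $\pH^{-1}(q_!(A\otimes C)).$ The latter has weights $\le w-1$ by (\ref{push} ii). As $\mathscr N$ is pure of weight $w,$ this image is zero.

The first triangle now shows that $\mathscr N$ is the image of $\pH^0(j_!A_U)$ in $\pH^0(q_!A).$ Consequently $\mathscr N$ extends $A_U,$ and over $\bar s$ it has no nonzero quotient supported on $Z.$ By semisimplicity it has no nonzero subobject supported on $Z$ either. These properties characterize $j_{!*}A_U$ (\cite{BBD}, 1.4.25).
\end{proof}

\begin{subremark}
The estimate on $C$ is a relative form of Deligne's observation that a proper surjection is injective on the top weight quotient of cohomology (\cite{Del1}, 8.2.5). For smooth \textit{symmetric} stacks over $\bb C,$ P\u adurariu \cite{Pad} showed that intersection cohomology is complementary to the classes induced from attractors. The integrality theorems of \cite{Hen,BDIKP} refine this. Those arguments rest on the slice theorem and on dimension estimates that need the symmetry.
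\end{subremark}

\section{Specialization of the intersection complex}\label{sec-main}

We first record some formal properties of the nearby cycles of an intersection complex. We then combine (\ref{push}), (\ref{attr-acyclic}) and (\ref{kernel}) to prove the main theorem.

\subsection{Nearby cycles of the intersection complex}

Let $Y$ be a flat $S$-scheme whose generic fiber has pure dimension $d.$ Its special fiber then has pure dimension $d$ as well.

\begin{subdefinition}
We say that \emph{the intersection complex of $Y$ specializes} if $\Psi(IC_{Y_\eta})\simeq IC_{Y_{\bar s}}.$ For a disjoint union of such schemes, possibly of different dimensions, we require this on each of them.
\end{subdefinition}

This holds if $Y$ is smooth over $S.$ More generally, it holds if there is a proper map from a smooth $S$-scheme to $Y$ that is a small resolution on both geometric fibers. Examples are the schemes of matrices of bounded rank and the Schubert schemes in Grassmannians. The property passes to open subschemes.

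\begin{sublemma}\label{formal}
\emph{(i)} There is a canonical Galois-equivariant injection
$$
\epsilon:\Lambda_{Y_{\bar s}}\longrightarrow\mathscr H^{-d}\Psi(IC_{Y_\eta}).
$$
It is an isomorphism if $Y\times_SS'$ is normal for every finite extension of traits $S'\to S.$

\emph{(ii)} If the intersection complex of $Y$ specializes, then the isomorphism $\Psi(IC_{Y_\eta})\simeq IC_{Y_{\bar s}}$ can be chosen to be Galois-equivariant. In particular the inertia group $I$ acts trivially.

\emph{(iii)} If moreover $G$ acts on $Y,$ then there is a locally acyclic complex $A\in D^b_c([Y/G])$ such that $A_\eta$ and $A_s$ are the intersection complexes of the two fibers of $[Y/G].$
\end{sublemma}

\begin{proof}
(i) The complex $IC_{Y_\eta}$ lies in degrees $\ge-d,$ and $\mathscr H^{-d}(IC_{Y_\eta})$ is the underived direct image of $\Lambda$ from a dense open subset. It contains $\Lambda,$ with equality if $Y_\eta$ is normal. Let $\epsilon$ be the composite
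$$
\Lambda\longrightarrow\mathscr H^0\Psi(\Lambda)\longrightarrow\mathscr H^0\Psi\big(\mathscr H^{-d}(IC_{Y_\eta})\big)=\mathscr H^{-d}\Psi(IC_{Y_\eta}).
$$
The first arrow is injective because the Milnor fibers are non-empty, by flatness. The second is injective by left exactness.

Let $\bar S$ be the normalization of $S$ in $\bar\eta.$ Under the additional hypothesis, $Y_\eta$ and $Y\times_S\bar S$ are normal. The strict localizations of $Y\times_S\bar S$ are then integral, so the Milnor fibers are connected. Hence both arrows are isomorphisms.

(ii) An automorphism of $IC_{Y_{\bar s}}$ is given by one nonzero scalar for each irreducible component. So there is exactly one isomorphism that takes $\epsilon(1)$ to $1$ over a dense open subset. Being unique, it is Galois-equivariant.

(iii) Let $u$ and $v$ be the inclusions of the generic and special fibers of $[Y/G],$ and let $IC$ be the intersection complex of the generic fiber. Define $A$ by the exact triangle
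$$
A\longrightarrow u_*IC\longrightarrow v_*\,{}^p\tau_{\ge1}v^*u_*IC\longrightarrow.
$$
Then $A_\eta=IC$ and $A_s={}^p\tau_{\le0}v^*u_*IC.$ The remaining claims can be checked after pullback to $Y,$ since $G$ is smooth with connected fibers. Over $\bar s$ the complex $v^*u_*IC$ becomes $R\Gamma(I,\Psi(IC)).$ So the specialization map identifies $A_{\bar s}$ with the $I$-invariants of the perverse sheaf $\Psi(IC).$ By (ii) these invariants are all of $\Psi(IC),$ and $A_s$ is the intersection complex.
\end{proof}

\subsection{The proof}

We return to a quotient $\pi:X\to M$ over $S,$ and begin with arbitrary pure coefficients.

\begin{subtheorem}\label{coeff}
Let $A\in D^b_c(\cX)$ be locally acyclic, with $A_\eta$ perverse and $A_s$ pure. Put $A_U=j^*q_!A.$ Then $A_{U,\eta}$ and $A_{U,s}$ are perverse, and
$$
\Psi(j_{!*}A_{U,\eta})\simeq j_{!*}A_{U,\bar s}.
$$
\end{subtheorem}

\begin{proof}
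Since $\Psi$ is $t$-exact, $A_s$ is perverse. The first assertion then follows from (\ref{finite} iii).

Consider the restriction map $a:q_!A\to q_!g_*g^*A$ on $M.$ Its formation commutes with passage to the fibers. For $t\in\{\eta,s\},$ let $\mathscr N_t$ be the kernel of $\pH^0(a_t).$ The source and the target of $a$ are locally acyclic, by (\ref{push} i) and (\ref{attr-acyclic}), so $\Psi(a_\eta)$ is identified with $a_{\bar s}.$ By the exactness of $\Psi$ and by (\ref{kernel}),
$$
\Psi(\mathscr N_\eta)\simeq\mathscr N_{\bar s}=j_{!*}A_{U,\bar s},
$$
and this perverse sheaf is semisimple.

The target of $a$ vanishes on $U,$ so $\mathscr N_\eta$ is a perverse extension of $A_{U,\eta}.$ Any such extension has $j_{!*}A_{U,\eta}$ as a subquotient, since the image of $\pH^0(j_!A_{U,\eta})$ in it surjects onto $j_{!*}A_{U,\eta}.$ Therefore $\Psi(j_{!*}A_{U,\eta})$ is a subquotient of $j_{!*}A_{U,\bar s},$ and hence is isomorphic to a direct summand. Its restriction to $U_{\bar s}$ is $\Psi(A_{U,\eta})\simeq A_{U,\bar s},$ so a complementary summand is supported on $Z_{\bar s}.$ An intermediate extension has no nonzero summand of this kind.
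\end{proof}

\begin{subtheorem}\label{main}
Let $\pi:X\to M$ be a quotient over $S.$ Assume that one of the following holds:

\emph{(a)} $X$ is flat over $S$ with equidimensional generic fiber, its intersection complex specializes, and $X^{\mathrm{st}}_\eta$ is dense in $X_\eta;$

\emph{(b)} $X$ is smooth over $S.$

\noindent Then there is a Galois-equivariant isomorphism
$$
\Psi(IC_{M_\eta})\simeq IC_{M_{\bar s}}.
$$
\end{subtheorem}

\begin{proof}
The scheme $M$ is flat over $S,$ since $\cO_M\subset\pi_*\cO_X$ is torsion-free. By (\ref{formal} ii) we may ignore the Galois action.

(a) The open set $U_\eta$ is dense in $M_\eta,$ and it has pure dimension $\dim X_\eta-\dim G_\eta.$ Let $A$ be the complex on $\cX$ given by (\ref{formal} iii). Its special fiber is pure by (\cite{BBD}, 5.3.2). By (\ref{finite} iii), the two fibers of $A_U$ are the intersection complexes of $U_\eta$ and $U_s.$ So (\ref{coeff}) gives
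$$
\Psi(IC_{M_\eta})\simeq j_{!*}IC_{U_{\bar s}}.
$$
By (\ref{formal} i), the support of the left side is all of $M_{\bar s}.$ Hence $U_{\bar s}$ is dense in $M_{\bar s},$ and the right side is $IC_{M_{\bar s}}.$

(b) We use induction on the rank of $T.$ The connected components of $X$ are invariant and correspond to those of $M,$ so we may assume that $X$ is connected. Then $X$ and $M$ are integral; let $d=\dim M_\eta.$ If $X^{\mathrm{st}}$ is non-empty, (a) applies. This covers the case of rank 0.

Suppose then that $Z=M.$ By (\ref{cover}), $M$ is the union of the images of finitely many finite maps $\nu_\lambda:M_\lambda\to M.$ Each $X^0_\lambda$ is smooth over $S,$ being the fixed scheme of a torus (\cite{CGP}, A.8.10). The scheme $M_\lambda$ is its quotient by $L_\lambda/\lambda(\Gm),$ which is split reductive of smaller rank. So the connected components of $M_\lambda$ are integral and flat, and their intersection complexes specialize by induction. As $M$ is irreducible, one such component $M'$ gives a finite surjection $\nu:M'\to M.$ In particular the fibers of $M'$ have pure dimension $d.$

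Over a dense open subset of $M_\eta$ the sheaf $\Lambda$ is a direct summand of $\nu_*\Lambda.$ Finite direct images commute with intermediate extensions, so $IC_{M_\eta}$ is a direct summand of $\nu_*IC_{M'_\eta}.$ Therefore $\Psi(IC_{M_\eta})$ is a direct summand of
$$
\Psi(\nu_*IC_{M'_\eta})\simeq\nu_*IC_{M'_{\bar s}}.
$$
The preimage of a dense open subset of $M_{\bar s}$ is dense in $M'_{\bar s},$ for reasons of dimension. It follows that $\Psi(IC_{M_\eta})$ is the intermediate extension of its restriction to any dense open subset of $M_{\bar s}.$ On a small enough one it is concentrated in degree $-d.$

For every finite extension $S'\to S,$ the scheme $M\times_SS'$ is the quotient of the regular scheme $X\times_SS',$ so it is normal. By (\ref{formal} i) we get $\mathscr H^{-d}\Psi(IC_{M_\eta})=\Lambda.$ Thus $\Psi(IC_{M_\eta})$ is the intermediate extension of $\Lambda[d].$
\end{proof}

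\subsection{Global consequences and examples}

\begin{anitem}
We call a scheme $Y$ \textit{semi-proper} over a base if it has an action of $\Gm$ and a proper equivariant map to a scheme $Y_0,$ affine over the base, such that $Y_0\git\Gm$ is finite over the base. This condition is stable under base change. Proper schemes are semi-proper, for the trivial action. So is $V\git G$ for a representation $V,$ with the action by scaling.
\end{anitem}

\begin{subcorollary}\label{global}
Let $Y$ be a semi-proper $S$-scheme whose intersection complex specializes, for instance a semi-proper quotient $M$ as in \emph{(\ref{main})}. Then there are Galois-equivariant isomorphisms $IH^n(Y_{\bar s})\simeq IH^n(Y_{\bar\eta}).$
\end{subcorollary}

\begin{proof}
Let $A$ be the complex on $[Y/\Gm]$ given by (\ref{formal} iii). Its direct image on $[Y_0/\Gm]$ is locally acyclic. By (\ref{gm}), the direct image with proper supports of $A|_Y$ on $Y_0\git\Gm$ is locally acyclic, and hence so is the one on $S.$ This proves the assertion for intersection cohomology with compact supports. Now apply Poincar\'e duality.
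\end{proof}

The next statement contains (\ref{intro-thm}). The last formula there follows by taking $S_0=\Spec\bb Z[1/\ell]$ and comparing with the analytic topology (\cite{BBD}, 6.1.2).

\begin{subtheorem}\label{constant}
Let $S_0$ be a connected scheme of finite type over $\bb Z[1/\ell],$ and let $X$ be a smooth $S_0$-scheme with an action of $G$ and a semi-proper quotient $M.$ Then $\dim IH^n(X_b\git G)$ is independent of the geometric point $b$ of $S_0.$
\end{subtheorem}

\begin{proof}
By (\ref{git} a) the number in question is $\dim IH^n(M_b).$ It depends only on the underlying point of $S_0,$ so it defines a function $\beta$ on $S_0.$ The intersection complex is obtained from a stratification by finitely many direct images and truncations. So $\beta$ is constructible, by generic base change and noetherian induction; see (\cite{SGA}, Th.\ finitude, 1.9), and (\cite{Sun}, 2.5) for adic coefficients.

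Let $D\subset S_0$ be an integral closed subscheme of dimension 1, with generic point $\xi,$ and let $x\in D$ be a closed point. Let $R$ be the completed local ring of the normalization of $D$ at a point above $x,$ and put $S=\Spec R.$ By (\ref{main} b) the intersection complex of $X_S\git G$ specializes. The map $X_S\git G\to(M_S)_{\mathrm{red}}$ is a universal homeomorphism. So $(M_S)_{\mathrm{red}}$ is flat and its intersection complex specializes too. It is semi-proper, and (\ref{global}) gives $\beta(x)=\beta(\xi).$

Now take an irreducible component of $S_0$ of positive dimension, and a dense open subset of it on which $\beta$ is constant. Every closed point of the component lies on a subscheme $D$ as above that meets this open subset. So $\beta$ is constant on the closed points of the component, and by constructibility on the whole component. As $S_0$ is connected, $\beta$ is constant.
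\end{proof}

\begin{subcorollary}\label{character}
Let $k$ be an algebraically closed field of characteristic $p\ne\ell,$ and let $V$ be a finite-dimensional representation of $G_k.$ The intersection Betti numbers of $V\git G$ and of $\bb P(V)\git G$ depend only on the character of $V.$ If this is also the character of a complex representation, they agree with the corresponding numbers for that representation.
\end{subcorollary}

\begin{proof}
The representation $V$ and a composition series of it are defined, with free subquotients, over a finitely generated subring $k_0\subset k.$ The Rees construction gives a representation over $k_0[t]$ whose fibers at $t=1$ and $t=0$ become $V$ and its semisimplification over $k.$ By (\ref{constant}) these have the same intersection Betti numbers, and the semisimplification is determined by the character. For the second assertion, choose a $G$-stable lattice in the complex representation and apply (\ref{constant}) over $\bb Z[1/\ell].$
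\end{proof}

\begin{subexample}\label{ex-sl2}
Let $G=SL_2$ and $V=\mathfrak{sl}_2^{\oplus4}.$ In characteristic 0 the group has no fixed point on $\bb P(V).$ In characteristic 2 the scalar matrices give a $\bb P^3$ of semistable fixed points. The first center of Kirwan's procedure thus exists only in the special fiber.

Over $\bb C,$ the quotient $\bb P(V)\git G$ is the quartic of singular symmetric $4\times4$ matrices in $\bb P^9,$ which is singular in codimension 2. In characteristic 2, the semisimplification $V'$ of $V$ is the sum of four trivial representations and four Frobenius twists of the standard one. So $\bb P(V')\git G$ is a weighted cone over the Grassmannian $Gr(2,4),$ with vertex a $\bb P^3$ of codimension 5. By (\ref{character}) these two varieties have the same intersection Betti numbers. In even degrees they are $1,1,2,2,2,2,2,1,1.$
\end{subexample}

\begin{subexample}
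The hypothesis on stable points in (\ref{main} a) cannot be dropped. Let $X$ be the reduced $S$-scheme of pairs $(m,v),$ where $m$ is a $2\times2$ matrix of trace $\varpi,$ $v$ is a column vector, and the matrix $(m\,|\,v)$ has rank $\le1.$ Adding the datum of a line that contains the three columns gives a smooth $S$-scheme $\widetilde X$ of relative dimension 3. The proper map $\widetilde X\to X$ is an isomorphism away from the origin of $X_s,$ over which the fiber is $\bb P^1.$ It is small on both fibers, so the intersection complex of $X$ specializes.

Let $\Gm$ act by scaling $v.$ There are no stable points, and the quotient $M$ is the family of surfaces $xy=z(\varpi-z),$ with smooth generic fiber. The locus $v=0$ in $\widetilde X$ is a simultaneous resolution of $M,$ with fiber $\bb P^1$ over the vertex of $M_s.$ Hence $\Psi(IC_{M_\eta})$ has a nonzero stalk in degree 0 at the vertex, whereas $IC_{M_{\bar s}}$ does not.
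\end{subexample}

Rational coefficients are used both in (\ref{finite}) and in the weight argument (\ref{kernel}). We do not know whether (\ref{main}) holds with coefficients in $\bb F_\ell.$

\end{document}
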